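\documentclass[10pt,reqno]{article}
\usepackage{amssymb,mathtools,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\setlist[enumerate,1]{label={\upshape(\alph*)}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\tribar}[1]{\mathopen{|\kern-1.5pt|\kern-1.5pt|}#1\mathclose{|\kern-1.5pt|\kern-1.5pt|}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{A Ma\~n\'e Lemma for All H\"older Cocycles}
\author{Claude}
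\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Ma\~n\'e lemma for every H\"older linear cocycle over a hyperbolic homeomorphism. No fiber-bunching, irreducibility, invertibility or genericity is assumed, and matrices may be replaced by compact operators. Up to a polynomial factor, the products of the cocycle never outgrow the maximal Lyapunov exponent, and they fall behind it at a definite rate away from a closed invariant set. This set carries exactly the Lyapunov maximizing measures. Thus the subordination principle and the superpolynomial approximation by periodic orbits, which Bochi and Garibaldi obtained under strong bunching, hold for all H\"older automorphisms. We also show that an extremal norm exists if and only if the normalized products are bounded, and that it can then be taken as regular as the cocycle. The degree of the polynomial factor can be arbitrarily large, already for invertible $4\times4$ matrices over full shifts.
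\end{abstract}

\section{Introduction}

\subsection{Ma\~n\'e lemmas}

Let $T\colon X\to X$ be a homeomorphism of a compact metric space, and let $\cL(E)$ be the space of bounded operators on a real Banach space $E$. A \emph{cocycle} is a continuous map $A\colon X\to\cL(E)$. Its products are $A^n(x)\coloneqq A(T^{n-1}x)\cdots A(x)$. The reader may keep in mind the case $E=\R^d$. The \emph{top Lyapunov exponent} of an invariant probability measure $\mu$ and the \emph{maximal Lyapunov exponent} are
$$
\chi_1(A,\mu)\coloneqq\lim_{n\to\infty}\frac1n\int\log\|A^n(x)\|\,d\mu(x),
\qquad
\beta(A)\coloneqq\lim_{n\to\infty}\frac1n\log\sup_{x\in X}\|A^n(x)\|.
$$
One has $\beta(A)=\max_\mu\chi_1(A,\mu)$, and the measures that attain this maximum are called \emph{Lyapunov maximizing}. We denote Birkhoff sums by $g^{(n)}\coloneqq\sum_{j=0}^{n-1}g\circ T^j$.

Suppose that $T$ is hyperbolic and that $A=e^f$ is a H\"older scalar function. The classical Ma\~n\'e lemma (see \cite{CLT,Bou1,Bou2}) says that $f$ is cohomologous to $\beta(A)-g$ for some H\"older function $g\ge0$. Hence
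\begin{equation}\label{e.scalar}
\log\|A^n(x)\|=n\beta(A)-g^{(n)}(x)+O(1).
\end{equation}
Two facts can be read from this formula. First, no orbit gains more than a constant over the maximal rate. Second, a measure is maximizing if and only if it is supported on a certain closed set. In particular the \emph{subordination principle} holds: an invariant measure carried by the support of a maximizing measure is also maximizing. Much of ergodic optimization starts from these facts, including the theorem of Contreras \cite{Con}.

The usual non-commutative substitute for the Ma\~n\'e lemma is an \emph{extremal norm}. This is a continuous family of norms $\tribar{\cdot}_x$ on $E$, uniformly equivalent to the given one, such that
$$
\tribar{A(x)v}_{Tx}\le e^{\beta(A)}\tribar{v}_x\qquad\text{for all $x\in X$, $v\in E$.}
$$
Its existence forces $A$ to be \emph{relatively product bounded}, that is, $\|A^n(x)\|\le Ce^{n\beta(A)}$. A Jordan block shows that this may fail. So one is led to ask what is true for \emph{all} H\"older cocycles. We prove that both facts above survive, provided that errors of order $\log n$ are allowed in the first one.

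\subsection{Previous results}

A matrix cocycle over a full shift is called \emph{one-step} if it depends only on the zeroth symbol. In that case $e^{\beta(A)}$ is the joint spectral radius of Rota and Strang \cite{RS}. Irreducible one-step cocycles have extremal norms \cite{Bar}, and the others can be put in block triangular form. This gives $\|A^n(x)\|\le Cn^{d-1}e^{n\beta(A)}$; see \cite{Jun}. Subordination and superpolynomial approximation by periodic orbits were proved in this setting by Morris \cite{Mor3,Mor1}.

The closest predecessor of the present work is the paper of Bochi and Garibaldi \cite{BG}. They consider H\"older automorphisms of vector bundles over transitive hyperbolic homeomorphisms, under a strong form of the fiber-bunching condition. They construct extremal norms in the irreducible case \cite[Corollary~5.1]{BG}. By induction on invariant subbundles, they deduce the polynomial bound, subordination, and superpolynomial approximation for all strongly bunched automorphisms \cite[Theorems~4.6, 7.1 and~7.2]{BG}. Their method rests on stable and unstable holonomies, and so it requires the cocycle to be nearly conformal. The derivative of an Anosov diffeomorphism, for instance, is never fiber-bunched.

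Without bunching, Kalinin \cite{Kal} showed that $\beta(A)$ is approximated by exponents of periodic orbits; see \cite{Mor2,BD} for quasi-compact operators. These theorems are qualitative, and do not control the error term $o(n)$ in the definition of $\beta(A)$. Recent work on the Ma\~n\'e lemma and its applications treats scalar or almost additive potentials \cite{JZZ,ZCZ}. We know of no published polynomial bound or subordination principle for arbitrary H\"older cocycles, even for $2\times2$ matrices.

\subsection{The main result}

The precise definitions are in Section~\ref{s.setting}. Hyperbolic homeomorphisms include Anosov diffeomorphisms, locally maximal hyperbolic sets, and subshifts of finite type; they need not be transitive. A cocycle is \emph{quasi-compact} if its essential growth rate is less than $\beta(A)$. When $\beta(A)>-\infty$, this is automatic for matrices and for compact operators. H\"older automorphisms of H\"older vector bundles are a special case.

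\begin{theorem}[Ma\~n\'e lemma]\label{t.main}
Let $T$ be a hyperbolic homeomorphism and let $A$ be a quasi-compact H\"older cocycle over $T$. Then there exist a nonempty compact invariant set $\cA\subseteq X$, a Lipschitz function $g\ge0$ whose zero set is $\cA$, a constant $C>0$, and an integer $k\ge0$ such that, for every $n\ge1$,
\begin{alignat}{2}
\|A^n(x)\|&\le C\,n^k\exp\big(n\beta(A)-g^{(n)}(x)\big)&\qquad&\text{for all }x\in X,\label{e.upper}\\
\|A^n(x)\|&\ge C^{-1}(1+\log n)^{-2k}\exp\big(n\beta(A)\big)&&\text{for all }x\in\cA.\label{e.lower}
\end{alignat}
\end{theorem}

Some compactness is needed, since there are weighted shift operators $L$ with $\|L^n\|=e^{\sqrt n}$.

Our second result tells exactly when an extremal norm exists.

\begin{theorem}\label{t.extremal}
Let $T$ be a hyperbolic homeomorphism and let $A$ be a $\theta$-H\"older cocycle with $\beta(A)>-\infty$. Then $A$ has an extremal norm if and only if it is relatively product bounded. In that case it has a $\theta$-H\"older extremal norm.
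\end{theorem}

The norms constructed in \cite{BG} have a smaller H\"older exponent than the cocycle, and a footnote in \cite[\S5.1]{BG} leaves open whether Bousch's way of avoiding this loss \cite{Bou2} extends to cocycles. Theorem~\ref{t.extremal} shows that the loss can always be avoided.

For cocycles that depend only on the future, we prove that irreducibility alone gives an extremal norm, and that the growth is at most $n^{d-1}e^{n\beta(A)}$ (Theorem~\ref{t.onesided}). Both statements are false for two-sided cocycles. For every $k\ge2$ we exhibit a Lipschitz cocycle in $\GL(4,\R)$, over a full shift, whose largest products grow exactly like $n^k$ (Theorem~\ref{t.example}). Therefore Theorem~\ref{t.main} cannot be proved by induction on invariant subbundles.

We use a different induction. We replace $A$ by a \emph{one-step} cocycle of operators, acting on objects that are H\"older functions of the future and distributions in the past. Spaces of this kind are borrowed from the theory of transfer operators \cite{BKL}. The new cocycle has the same maximal exponent, and it is quasi-compact however far $A$ is from being conformal. Indeed, the effect of a distant symbol on a product is weighed against the maximal growth rate only, and inverse matrices never appear. We then put the operators in block triangular form, with finitely many product bounded blocks. This step adapts arguments of Turovskii and Shulman \cite{Tur,ST}. The blocks need not correspond to subbundles, and their number may exceed the dimension.

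\subsection{Consequences}

In Section~\ref{s.app} we obtain the following properties.
\begin{itemize}
\item Every quasi-compact H\"older cocycle satisfies the subordination principle (Theorem~\ref{t.subordination}).
\item For every H\"older automorphism of a vector bundle, periodic orbits of period at most $n$ approximate the maximal exponent with an error smaller than any power of $1/n$ (Theorem~\ref{t.periodic}).
\item The maximal exponent is pointwise H\"older continuous at every H\"older automorphism, even with respect to $C^0$ perturbations (Theorem~\ref{t.continuity}). For the joint spectral radius, a result of this type is due to Epperlein and Wirth \cite{EW}.
\end{itemize}
All of this applies to the derivative of any $C^{1+\alpha}$ diffeomorphism over a locally maximal hyperbolic set.

\subsection{Organization of the paper}

Section~\ref{s.setting} fixes the setting and reduces Theorem~\ref{t.main} to the full shift. The one-step cocycle is constructed in Section~\ref{s.onestep} and triangularized in Section~\ref{s.subspaces}. Theorem~\ref{t.main} is proved in Section~\ref{s.growth}. Extremal norms are the subject of Section~\ref{s.norms}, and applications that of Section~\ref{s.app}. Appendix~\ref{s.technical} proves some standard facts about shadowing. Appendix~\ref{s.example} contains the example and a few questions.

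\section{The H\"older setting}\label{s.setting}

H\"older exponents lie in $(0,1]$. The letter $C$ stands for constants that may change from line to line, and that do not depend on points, words or lengths.

\subsection{Hyperbolic homeomorphisms}

We say that a bi-Lipschitz homeomorphism $T$ of $(X,\dd)$ is \emph{hyperbolic} if there are constants $C_0\ge1$, $\delta_0>0$ and $\lambda\in(0,1)$ such that, for all $\delta\le\delta_0$:
\begin{itemize}
\item[(H1)] if $\dd(T^jx,T^jy)\le\delta$ for all $|j|\le m$, then $\dd(x,y)\le C_0\lambda^m\delta$;
\item[(H2)] if $\dd(Tx_j,x_{j+1})\le\delta$ for all $j\in\Z$, then some $y\in X$ satisfies $\dd(T^jy,x_j)\le C_0\delta$ for all $j\in\Z$.
\end{itemize}
The hyperbolic homeomorphisms of \cite[\S2.4]{BG} have these properties. Property (H2) is \cite[Theorem~2]{Sak}. Property (H1) and the next two lemmas are proved in Appendix~\ref{s.technical}.

\begin{lemma}\label{l.cover}
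There are a subshift of finite type $(\Sigma,\sigma)$, defined by a list of allowed pairs of symbols, and a H\"older surjection $\pi\colon\Sigma\to X$ such that $\pi\circ\sigma=T\circ\pi$.
\end{lemma}

\begin{lemma}\label{l.shadow}
Given $\theta$, there are $\delta_1>0$ and $C>0$ with the following property. If $\dd(Tx_j,x_{j+1})\le\delta_1$ for $0\le j\le n-2$, then there is $y\in X$ such that
$$
\sum_{j=0}^{n-1}\dd(x_j,T^jy)^\theta\le C\sum_{j=0}^{n-2}\dd(Tx_j,x_{j+1})^\theta.
$$
\end{lemma}

\subsection{Quasi-compact cocycles}

For a bounded operator $L$, let $\|L\|_\ess$ be the infimum of those $r>0$ such that the image of the unit ball is covered by finitely many balls of radius $r$. This is a submultiplicative seminorm. It is bounded by $\|L\|$ and vanishes on compact operators. We need two further properties.
\begin{itemize}
\item If $V\subseteq V'$ are closed invariant subspaces and $Q=V'/V$, then the induced operator satisfies $\|L|_Q\|\le\|L\|$ and $\|L|_Q\|_\ess\le2\|L\|_\ess$. The factor $2$ comes from moving the centers of the balls into $V'$.
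\item $\|L^*\|_\ess\le2\|L\|_\ess$. Indeed, suppose that balls of radius $r$ and centers $y_1,\dots,y_N$ cover the image of the unit ball. If two functionals $\xi$, $\xi'$ of norm at most $1$ differ by at most $\eta$ at each $y_i$, then $\|L^*(\xi-\xi')\|\le2r+\eta$. The dual unit ball splits into finitely many sets of functionals that are close in this sense.
\end{itemize}
A cocycle $A$ is \emph{quasi-compact} if
$$
\beta_\ess(A)\coloneqq\lim_{n\to\infty}\frac1n\log\sup_{x\in X}\|A^n(x)\|_\ess<\beta(A).
$$

We use the following variational principle; see \cite[Appendix~A]{Mor3}. If $f_n\colon X\to[0,\infty)$ are continuous functions with $f_{n+m}\le(f_n\circ T^m)\,f_m$, then
\begin{equation}\label{e.variational}
\lim_{n\to\infty}\frac1n\log\sup f_n=\max_{\mu\text{ ergodic}}\ \inf_{n\ge1}\frac1n\int\log f_n\,d\mu.
\end{equation}
It applies both to $\|A^n(x)\|$ and to $\|A^n(x)\|_\ess$.

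\subsection{Vector bundles}

Let $\Phi$ be a $\theta$-H\"older automorphism of a $\theta$-H\"older vector bundle $\E$ of finite rank, covering $T$, as in \cite[\S2]{BG}. With a partition of unity, we can realize $\E$ as a $\theta$-H\"older subbundle of a trivial bundle $X\times\R^N$. Let $P_x$ be the orthogonal projection onto $\E_x$. Then $A(x)\coloneqq\Phi_xP_x$ is a $\theta$-H\"older matrix cocycle, and $\|A^n(x)\|=\|\Phi^n_x\|$ for $n\ge1$. An extremal norm for $A$ restricts to one for $\Phi$. So Theorems~\ref{t.main} and~\ref{t.extremal} apply to $\Phi$.

\subsection{Passing to the full shift}

Let $\cS$ be the alphabet of the subshift $\Sigma$ of Lemma~\ref{l.cover}, and let $\Omega\coloneqq\cS^\Z$. A cocycle $B$ over $(\Omega,\sigma)$ is H\"older if there are $K>0$ and $\vartheta\in(0,1)$ such that, for all $m\ge0$,
\begin{equation}\label{e.holder}
\omega_i=\omega'_i\ \text{ for }|i|<m\quad\Longrightarrow\quad\|B(\omega)-B(\omega')\|\le K\vartheta^m.
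\end{equation}
We call $B$ \emph{normalized} if it is H\"older and $\beta_\ess(B)<\beta(B)=0$.

\begin{lemma}\label{l.full}
Let $A$ be a quasi-compact H\"older cocycle over $T$ with $\beta(A)=0$. There is a normalized cocycle $B$ over $\Omega$ such that $B=A\circ\pi$ on $\Sigma$, and $B(\omega)=0$ whenever the pair $\omega_0\omega_1$ is not allowed.
\end{lemma}

\begin{proof}
In each centered cylinder that meets $\Sigma$, including $\Omega$ itself, choose a point of $\Sigma$. For $\omega\notin\Sigma$, let $r(\omega)$ be the point chosen in the smallest such cylinder containing $\omega$. For $\omega\in\Sigma$, let $r(\omega)\coloneqq\omega$. If two sequences agree for $|i|<m$, then so do their images under $r$. Put $B(\omega)\coloneqq A(\pi(r(\omega)))$ if $\omega_0\omega_1$ is allowed, and $B(\omega)\coloneqq0$ otherwise. This cocycle is H\"older.

An invariant measure that is not supported on $\Sigma$ gives positive mass to the set $\{B=0\}$. By \eqref{e.variational}, the rates $\beta(B)$ and $\beta_\ess(B)$ can therefore be computed over $\Sigma$. They equal those of $A$, because $\pi$ is onto.
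\end{proof}

\section{Reduction to a one-step cocycle}\label{s.onestep}

Given operators $(L_a)_{a\in\cS}$ and a word $w=w_0\cdots w_{n-1}$, we write $|w|\coloneqq n$ and $L_w\coloneqq L_{w_{n-1}}\cdots L_{w_0}$. The empty word gives the identity. We identify the family $(L_a)$ with the cocycle $\omega\mapsto L_{\omega_0}$.

\begin{proposition}\label{p.onestep}
Let $B$ be a normalized cocycle over $\Omega$. There are a normalized family $(L_a)$ of operators on a Banach space $\cB$ and constants $C>0$, $\tau\in(0,1)$ such that, for all $\omega\in\Omega$, $n\ge0$ and $w=\omega_0\cdots\omega_{n-1}$,
\begin{equation}\label{e.compare}
\|B^n(\omega)\|\le\|L_w\|\le C\sum_{\substack{i,j\ge0\\ i+j\le n}}\tau^{i+j}\,\|B^{n-i-j}(\sigma^i\omega)\|.
\end{equation}
\end{proposition}

We remove first the dependence on the future, and then the dependence on the past.

\subsection{Removing the future}

\begin{lemma}\label{l.future}
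Let $B\colon\Omega\to\cL(E)$ be normalized. There are a normalized cocycle $\widehat B\colon\Omega\to\cL(\widehat E)$ and constants $C>0$, $\tau\in(0,1)$ such that:
\begin{enumerate}
\item $\widehat B(\omega)$ depends only on $(\omega_i)_{i\le0}$, and if $B(\omega)$ depends only on $(\omega_i)_{i\ge0}$, then $\widehat B(\omega)$ depends only on $\omega_0$;
\item $\|B^n(\omega)\|\le\|\widehat B^n(\omega)\|\le C\sum_{j=0}^n\tau^j\|B^{n-j}(\omega)\|$ for all $\omega$ and $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ and $\vartheta$ be as in \eqref{e.holder}, and let $\kappa\coloneqq\sqrt\vartheta$. Let $\Omega^+$ be the space of one-sided sequences $q=(q_i)_{i\ge0}$, and let $\omega^+\coloneqq(\omega_i)_{i\ge0}$. For a function $\phi$ from $\Omega^+$ to a Banach space, put
$$
\|\phi\|_\kappa\coloneqq\max\Big\{\sup_q\|\phi(q)\|,\ \sup_{q\ne q'}\kappa^{-m(q,q')}\|\phi(q)-\phi(q')\|\Big\},
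$$
where $m(q,q')$ is the length of the longest common prefix. If $G$ is operator-valued, then $\|G\phi\|_\kappa\le2\|G\|_\kappa\|\phi\|_\kappa$. Let $\widehat E$ be the Banach space of functions $\phi\colon\Omega^+\to E$ with $\|\phi\|_\kappa<\infty$.

Denote by $\omega\wedge_nq\in\Omega$ the sequence whose coordinates are $\omega_i$ for $i<n$ and $q_{i-n}$ for $i\ge n$. Define
$$
(\widehat B(\omega)\phi)(q)\coloneqq B(\omega\wedge_1q)\,\phi(\omega_0q).
$$
Property (a) is clear. By induction, if $w=\omega_0\cdots\omega_{n-1}$ then
\begin{equation}\label{e.iterate}
(\widehat B^n(\omega)\phi)(q)=G_{n,\omega}(q)\,\phi(wq),\qquad\text{where }G_{n,\omega}(q)\coloneqq B^n(\omega\wedge_nq).
\end{equation}

\smallskip\noindent\emph{Norm estimates.}
Since $\beta(B)=0$, we have $\|B^j(\omega)\|\le C\kappa^{-j}$. Suppose that $\eta,\eta'\in\Omega$ agree at all indices less than $n+m$, where $m\ge0$. From the identity
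$$
B^n(\eta')-B^n(\eta)=\sum_{j=1}^nB^{j-1}(\sigma^{n-j+1}\eta')\big[B(\sigma^{n-j}\eta')-B(\sigma^{n-j}\eta)\big]B^{n-j}(\eta)
$$
and from \eqref{e.holder}, which bounds the bracket by $K\vartheta^{j+m}$, we get
\begin{equation}\label{e.telescope}
\|B^n(\eta')-B^n(\eta)\|\le C\vartheta^m\sum_{j=1}^n\kappa^j\|B^{n-j}(\eta)\|.
\end{equation}
Taking $m=0$ and $\eta=\omega$, with $t$ in place of $n$, we find
$$
\|B^t(\omega\wedge_nq)\|\le C\sum_{j=0}^t\kappa^j\|B^{t-j}(\omega)\|\qquad\text{for }0\le t\le n.
$$
Now apply \eqref{e.telescope} to $\eta=\omega\wedge_nq$ and $\eta'=\omega\wedge_nq'$, with $m=m(q,q')$, and insert the last inequality. For any fixed $\tau\in(\kappa,1)$, the result is
\begin{equation}\label{e.G}
\|G_{n,\omega}\|_\kappa\le C\sum_{j=0}^n(j+1)\kappa^j\|B^{n-j}(\omega)\|\le C\sum_{j=0}^n\tau^j\|B^{n-j}(\omega)\|.
\end{equation}
The map $\phi\mapsto\phi(w\,\cdot)$ has norm at most $1$, so this proves the upper bound in (b). For the lower bound, take $\phi$ constant and $q=(\sigma^n\omega)^+$ in \eqref{e.iterate}. It follows that $\beta(\widehat B)=0$, and that $\|G_{n,\omega}\|_\kappa\le e^{o(n)}$ uniformly in $\omega$.

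\smallskip\noindent\emph{H\"older continuity.}
Suppose that $\omega$ and $\omega'$ agree for $|i|<l$, where $l\ge1$. Let $\Gamma\coloneqq G_{1,\omega}-G_{1,\omega'}$. Then $\|\Gamma(q)\|\le K\vartheta^l$, and for $m=m(q,q')$,
$$
\|\Gamma(q)-\Gamma(q')\|\le2K\vartheta^{\max\{l,m\}}\le2K\kappa^l\kappa^m.
$$
Hence $\|\widehat B(\omega)-\widehat B(\omega')\|\le4K\kappa^l$.

\smallskip\noindent\emph{Quasi-compactness.}
Let $e_\omega\colon\widehat E\to E$ be evaluation at $\omega^+$. Regard $G_{n,\omega}$ as the operator $v\mapsto G_{n,\omega}(\cdot)v$ from $E$ to $\widehat E$. Since $\|\phi(w\,\cdot)-\phi(\omega^+)\|_\kappa\le\kappa^n\|\phi\|_\kappa$, formula \eqref{e.iterate} gives
$$
\|\widehat B^n(\omega)-G_{n,\omega}\,e_\omega\|\le\kappa^ne^{o(n)}
\qquad\text{and}\qquad
e_{\sigma^n\omega}\,\widehat B^n(\omega)=B^n(\omega)\,e_\omega.
$$
So $\widehat B^{2n}(\omega)=\widehat B^n(\sigma^n\omega)\widehat B^n(\omega)$ is within $\kappa^ne^{o(n)}$ of $G_{n,\sigma^n\omega}\,B^n(\omega)\,e_\omega$. Therefore
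$$
\|\widehat B^{2n}(\omega)\|_\ess\le e^{o(n)}\big(\|B^n(\omega)\|_\ess+\kappa^n\big),
$$
and $\beta_\ess(\widehat B)\le\frac12\max\{\beta_\ess(B),\log\kappa\}<0$.
\end{proof}

\subsection{Removing the past}

\begin{proof}[Proof of Proposition~\ref{p.onestep}]
Let $(R\omega)_i\coloneqq\omega_{-i}$. For a cocycle $D$ over $\Omega$, define $D^\dagger(\omega)\coloneqq D(R\omega)^*$. Then
\begin{equation}\label{e.dagger}
(D^\dagger)^n(\omega)=D^n(R\sigma^{n-1}\omega)^*.
\end{equation}
So $D^\dagger$ is normalized whenever $D$ is.

Let $D\coloneqq(\widehat B)^\dagger$. It depends only on the coordinates $i\ge0$. By Lemma~\ref{l.future}(a), the normalized cocycle $L\coloneqq(\widehat D)^\dagger$ depends only on $\omega_0$. Apply Lemma~\ref{l.future}(b) to $D$ at the point $R\sigma^{n-1}\omega$, and use \eqref{e.dagger} on both sides. Since $R\sigma^{n-i-1}R\sigma^{n-1}=\sigma^i$, we obtain
$$
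\|\widehat B^n(\omega)\|\le\|L_w\|\le C\sum_{i=0}^n\tau^i\|\widehat B^{n-i}(\sigma^i\omega)\|
$$
for some $\tau<1$. Lemma~\ref{l.future}(b) for $B$ now gives \eqref{e.compare}, with the larger of the two values of $\tau$.
\end{proof}

\section{Invariant subspaces}\label{s.subspaces}

Fix a normalized family $(L_a)_{a\in\cS}$ on a Banach space $\cB$. \emph{Invariant subspaces} are closed, and invariant under every $L_a$. A \emph{subquotient} is a quotient $Q=V'/V$ of two nested invariant subspaces. It is \emph{product bounded} if $\sup_w\|L_w|_Q\|<\infty$, and \emph{critical} if the induced family has maximal exponent $0$. A subquotient that is not critical has negative maximal exponent, and so it is product bounded.

\begin{theorem}\label{t.triangular}
There is a finite chain of invariant subspaces $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_s=\cB$ such that each $V_j/V_{j-1}$ is product bounded.
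\end{theorem}

The theorem follows from two lemmas. As we said, they are close to arguments in \cite{Tur,ST}. We give full proofs.

\subsection{Splitting an unbounded block}

\begin{lemma}\label{l.split}
If a subquotient $Q$ is not product bounded, then it has an invariant subspace $W$ such that $W$ and $Q/W$ are both critical.
\end{lemma}

\begin{proof}
We work in $Q$, and denote its unit ball by $U$. The induced family is normalized. For $\epsilon>0$, let
$$
N_\epsilon(v)\coloneqq\sup_we^{-\epsilon|w|}\|L_wv\|,\qquad M_\epsilon\coloneqq\sup_we^{-\epsilon|w|}\|L_w\|=\sup_{v\in U}N_\epsilon(v).
$$
The numbers $M_\epsilon$ are finite, and tend to infinity as $\epsilon\to0$. Moreover
\begin{equation}\label{e.bellman}
N_\epsilon(v)=\max\big\{\|v\|,\ e^{-\epsilon}\max_aN_\epsilon(L_av)\big\}.
\end{equation}
Let $\epsilon$ tend to $0$ along a sequence, and take all limits along a fixed free ultrafilter. Then $N(v)\coloneqq\lim N_\epsilon(v)/M_\epsilon$ is a seminorm with $N(v)\le\|v\|$. By \eqref{e.bellman},
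\begin{equation}\label{e.calibrated}
N(v)=\max_aN(L_av).
\end{equation}
So $W\coloneqq\{v : N(v)=0\}$ is an invariant subspace.

\smallskip\noindent\emph{The quotient $Q/W$ is critical.}
By quasi-compactness, there are $m\ge1$ and a finite set $P\subset Q$ such that $L_w(U)\subseteq P+\frac12U$ whenever $|w|=m$. Iterating \eqref{e.bellman} $m$ times gives
$$
M_\epsilon\le C+\max_{v\in P}N_\epsilon(v)+\tfrac12M_\epsilon,
$$
with $C$ independent of $\epsilon$. Hence $N(v)\ge\frac12$ for some $v\in P$. By \eqref{e.calibrated}, there are words $w$ of every length with $N(L_wv)\ge\frac12$. Since $N$ is bounded by the distance to $W$, the maximal exponent on $Q/W$ is not negative.

\smallskip\noindent\emph{The subspace $W$ is critical.}
For each $\epsilon$, choose $v\in U$ and a word $w=w_0\cdots w_{n-1}$ such that $e^{-\epsilon n}\|L_wv\|\ge M_\epsilon/2$. The length $n=n_\epsilon$ tends to infinity, because $M_\epsilon$ does. For $0\le t\le n$, put
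$$
u_{\epsilon,t}\coloneqq e^{-\epsilon n}M_\epsilon^{-1}L_{w_0\cdots w_{n-t-1}}v.
$$
Then
$$
\|u_{\epsilon,t}\|\le N_\epsilon(u_{\epsilon,t})\le1,\qquad\|u_{\epsilon,0}\|\ge\tfrac12,
$$
and $u_{\epsilon,t}$ is the image of $u_{\epsilon,t+1}$ under one of the operators $L_a$.

Fix $t$. For every $m$, all but finitely many of the vectors $u_{\epsilon,t}$ belong to $\bigcup_{|w'|=m}L_{w'}(U)$. This set is covered by finitely many balls whose radius tends to $0$ as $m\to\infty$. So the sequence $(u_{\epsilon,t})_\epsilon$ is totally bounded, and has a limit $u_t\in U$ in norm. We have
$$
N(u_t)\le\lim\big(M_\epsilon^{-1}N_\epsilon(u_{\epsilon,t})+\|u_t-u_{\epsilon,t}\|\big)=0,
$$
so $u_t\in W$. As the alphabet is finite, $u_0=L_{w'}u_t$ for some word $w'$ of length $t$. Thus $\|L_{w'}|_W\|\ge\|u_0\|\ge\frac12$. Since $t$ is arbitrary, $W$ is critical.
\end{proof}

\subsection{Counting the critical blocks}

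\begin{lemma}\label{l.count}
There is an upper bound for the number of critical quotients $V_j/V_{j-1}$ in finite chains of invariant subspaces of $\cB$.
\end{lemma}

\begin{proof}
Let $U$ be the unit ball of $\cB$. Choose $m$ such that $\bigcup_{|w|=m}L_w(U)$ is covered by finitely many balls of radius $\frac14$, say by $r$ of them.

If $Q=V_j/V_{j-1}$ is critical, then by submultiplicativity some word $w$ of length $m$ has $\|L_w|_Q\|\ge1$. So there is a vector $y_j\in L_w(U\cap V_j)$ whose distance to $V_{j-1}$ is greater than $\frac12$. If $i<j$ are two critical indices, then $y_i\in V_{j-1}$, and hence $\|y_i-y_j\|>\frac12$. It follows that there are at most $r$ critical indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.triangular}]
Among the finite chains from $0$ to $\cB$, take one with the largest number of critical quotients. If one of its quotients were not product bounded, Lemma~\ref{l.split} would give a refinement with one more critical quotient.
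\end{proof}

\section{Bounding the growth}\label{s.growth}

In this section we prove Theorem~\ref{t.main}. Rescaling $A$, we assume that $\beta(A)=0$. Let $B$ be given by Lemma~\ref{l.full}, the family $(L_a)$ by Proposition~\ref{p.onestep}, and the chain $(V_j)$ by Theorem~\ref{t.triangular}. Put $Q_j\coloneqq V_j/V_{j-1}$ and $k\coloneqq s-1$.

\subsection{Calibrated words}

The formula $v\mapsto\sup_w\|L_wv\|$ defines an equivalent norm on $Q_j$. Let $\rho_j(w)$ be the operator norm of $L_w|_{Q_j}$ with respect to it. Then
$$
\rho_j(w)\le1,\qquad\rho_j(ww')\le\rho_j(w)\rho_j(w'),\qquad C^{-1}\rho_j(w)\le\|L_w|_{Q_j}\|\le C\rho_j(w).
$$
We say that $w$ is \emph{$j$-calibrated} if $\rho_j(w)=1$. Subwords of such a word are also $j$-calibrated. We say that $w$ is \emph{lossy} if it is not $j$-calibrated for any $j$.

Let $\widetilde\cA\subseteq\Omega$ be the set of sequences that contain no lossy word. It is compact and invariant. A sequence $\omega$ lies outside $\widetilde\cA$ if and only if $\omega_{-l}\cdots\omega_l$ is lossy for all large $l$. Let $\#_u(w)$ denote the number of occurrences of a word $u$ in $w$.

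\begin{lemma}\label{l.upper}
We have $\|L_w\|\le C(1+|w|)^k$ for all $w$. Moreover, for each lossy word $u$ there are constants $C_u,c_u>0$ such that
$$
\|L_w\|\le C_u(1+|w|)^ke^{-c_u\#_u(w)}\qquad\text{for all }w.
$$
\end{lemma}

\begin{proof}
We claim that, for $2\le j\le s$,
\begin{equation}\label{e.duhamel}
\|L_w|_{V_j}\|\le C\rho_j(w)+C\sum_{w=w'aw''}\rho_j(w')\,\|L_{w''}|_{V_{j-1}}\|,
\end{equation}
where the sum runs over the ways of marking one letter $a$ of $w$.

Indeed, let $n=|w|$ and let $y_0\in V_j$ be a unit vector. For $1\le t\le n$, choose $y_t\in V_j$ congruent to $L_{w_0\cdots w_{t-1}}y_0$ modulo $V_{j-1}$, with norm at most twice the norm of its class. Then $\|y_t\|\le C\rho_j(w_0\cdots w_{t-1})$. The vector $z_t\coloneqq L_{w_t}y_t-y_{t+1}$ lies in $V_{j-1}$ and obeys a bound of the same form. Since
$$
L_wy_0=y_n+\sum_{t=0}^{n-1}L_{w_{t+1}\cdots w_{n-1}}z_t,
$$
the claim follows.

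As $V_1=Q_1$, induction gives $\|L_w|_{V_j}\|\le C(1+|w|)^{j-1}$, which is the first assertion.

Now let $u$ be lossy. Among the occurrences of $u$ in $w$, at least $\#_u(w)/|u|$ can be chosen pairwise disjoint. Hence there is $c_u>0$ such that $\rho_j(w)\le e^{-c_u\#_u(w)}$ for all $j$ and $w$. Also,
$$
\#_u(w'aw'')\le\#_u(w')+\#_u(w'')+|u|.
$$
So the same induction gives $\|L_w|_{V_j}\|\le C_u(1+|w|)^{j-1}e^{-c_u\#_u(w)}$.
\end{proof}

\begin{lemma}\label{l.lower}
The set $\widetilde\cA$ is nonempty and contained in $\Sigma$. For all $\omega\in\widetilde\cA$ and $n\ge1$,
$$
\|B^n(\omega)\|\ge C^{-1}(1+\log n)^{-2k}.
$$
\end{lemma}

\begin{proof}
Suppose that $\widetilde\cA$ is empty. By compactness, all words of some fixed length are lossy. Every long word then contains one of these with a frequency bounded away from zero. By Lemma~\ref{l.upper}, the maximal exponent of $(L_a)$ is negative, a contradiction.

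Let $\omega\in\widetilde\cA$ and $l\ge1$, and put $w\coloneqq\omega_{-l}\cdots\omega_{n+l-1}$. This word is $j$-calibrated for some $j$, so $\|L_w\|\ge\|L_w|_{Q_j}\|\ge c$ for a constant $c>0$.

We bound $\|L_w\|$ from above by \eqref{e.compare}, applied at the point $\sigma^{-l}\omega$. By \eqref{e.compare} and Lemma~\ref{l.upper}, every product of $B$ of length $t$ has norm at most $C(1+t)^k$. In the terms with $i,j\le l$, the product consists of $B^n(\omega)$ flanked by two products of length at most $l$. In the remaining terms, the weights $\tau^{i+j}$ add up to at most $C\tau^l$. Therefore
$$
c\le C(1+l)^{2k}\|B^n(\omega)\|+C\tau^l(1+n+2l)^k.
$$
Take $l=\lceil K_1(1+\log n)\rceil$, where $K_1$ is a large constant. Then the last term is at most $c/2$, and the desired inequality follows.

In particular $B$ does not vanish on the invariant set $\widetilde\cA$. So its points contain only allowed pairs.
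\end{proof}

\subsection{Proof of the Ma\~n\'e lemma}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\cA\coloneqq\pi(\widetilde\cA)$. It is nonempty, compact and invariant. Since $B=A\circ\pi$ on $\Sigma$, Lemma~\ref{l.lower} gives \eqref{e.lower}.

For $i\ge1$, let
$$
X_i\coloneqq\{x\in X : \dd(x,\cA)\ge1/i\},\qquad
g_i(x)\coloneqq\min\big\{1,\ \max\{0,\dd(x,\cA)-1/i\}\big\}.
$$
The function $g_i$ is $1$-Lipschitz, and is bounded by the indicator function of $X_i$. The compact set $\pi^{-1}(X_i)$ is disjoint from $\widetilde\cA$. Hence there is $l=l_i$ such that $\omega_{-l}\cdots\omega_l$ is lossy for every $\omega$ in this set.

Given $x\in X$, choose $\omega\in\pi^{-1}(x)$ and let $w\coloneqq\omega_0\cdots\omega_{n-1}$. Then
$$
g_i^{(n)}(x)\le2l+\sum_u\#_u(w),
$$
where $u$ runs over the finitely many lossy words of length $2l+1$. We apply Lemma~\ref{l.upper} to the most frequent of these words, or use its first assertion if there are none. Since $\|A^n(x)\|\le\|L_w\|$, we find constants $C_i\ge1$ and $c_i\in(0,1]$ such that
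\begin{equation}\label{e.each}
\|A^n(x)\|\le C_i\,n^k\exp\big(-c_i\,g_i^{(n)}(x)\big)\qquad\text{for all $x\in X$, $n\ge1$.}
\end{equation}

Choose weights $p_i>0$ with $\sum p_i=1$ and $\sum p_i\log C_i<\infty$. The geometric mean of the inequalities \eqref{e.each} with these weights is \eqref{e.upper}, for $g\coloneqq\sum p_ic_ig_i$. This function is $1$-Lipschitz, and it vanishes exactly on $\cA$.
\end{proof}

\section{Construction of extremal norms}\label{s.norms}

\subsection{Extremal norms for relatively product bounded cocycles}

A family of norms is called \emph{$\theta$-H\"older} if $\tribar{v}_x\le e^{K\dd(x,y)^\theta}\tribar{v}_y$ for some constant $K$ and all $x$, $y$, $v$. We obtain such a norm by maximizing over pseudo-orbits, with a penalty for each jump. In the scalar case this idea appears in \cite{Bou2}.

\begin{proof}[Proof of Theorem~\ref{t.extremal}]
An extremal norm clearly implies relative product boundedness. Conversely, rescale so that $\beta(A)=0$, and suppose that $\|A^n(x)\|\le M$ for all $x$ and all $n\ge0$. For a finite string $\mathbf x=(x_0,\dots,x_{n-1})$ of points of $X$, with $n\ge1$, let
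$$
A(\mathbf x)\coloneqq A(x_{n-1})\cdots A(x_0),\qquad J(\mathbf x)\coloneqq\sum_{j=0}^{n-2}\dd(Tx_j,x_{j+1})^\theta.
$$
We claim that there is $K>0$ such that
\begin{equation}\label{e.strings}
\|A(\mathbf x)\|\le Me^{KJ(\mathbf x)}\qquad\text{for every string }\mathbf x.
\end{equation}

Assume first that no jump exceeds $\delta_1$, and take $y$ from Lemma~\ref{l.shadow}. Write $A(x_j)=A(T^jy)+\Delta_j$, so that $\sum_j\|\Delta_j\|\le CJ(\mathbf x)$. Expand the product $A(\mathbf x)$. A term with $r$ factors $\Delta_j$ contains $r+1$ products along the orbit of $y$, possibly empty. Hence
$$
\|A(\mathbf x)\|\le M\prod_j\big(1+M\|\Delta_j\|\big)\le Me^{CMJ(\mathbf x)}.
$$
A general string can be cut at the jumps larger than $\delta_1$. Each cut costs one more factor $M$, and $M\le e^{K\delta_1^\theta}$ if $K$ is large. This proves \eqref{e.strings}.

Now define
$$
\tribar{v}_x\coloneqq\max\Big\{\|v\|,\ \sup_{\mathbf x}\,e^{-K\dd(x,x_0)^\theta-KJ(\mathbf x)}\|A(\mathbf x)v\|\Big\}.
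$$
By \eqref{e.strings}, this is a norm that lies between $\|v\|$ and $M\|v\|$. It is $\theta$-H\"older because $\dd^\theta$ satisfies the triangle inequality.

It remains to check that $\tribar{A(x)v}_{Tx}\le\tribar{v}_x$. The term $\|A(x)v\|$ on the left appears on the right, for the string $(x)$. The term of a string $\mathbf x$ on the left appears on the right, for the string $(x,x_0,\dots,x_{n-1})$.
\end{proof}

\subsection{Irreducible cocycles over one-sided shifts}

As in \cite{BG}, we call a $\theta$-H\"older automorphism \emph{irreducible} if it has no nontrivial $\theta$-H\"older invariant subbundle.

\begin{theorem}\label{t.onesided}
Let $\Sigma$ be a subshift of finite type with irreducible transition matrix. Let $A\colon\Sigma\to\GL(d,\R)$ be $\theta$-H\"older and depend only on the coordinates $i\ge0$. If $A$ is irreducible, then it has a $\theta$-H\"older extremal norm. In any case, $\|A^n(x)\|\le Cn^{d-1}e^{n\beta(A)}$ for all $x$ and $n\ge1$.
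\end{theorem}

\begin{proof}
Assume that $\beta(A)=0$. Regard $A$ as a function on the one-sided subshift $\Sigma^+$, and let $\vartheta$ be the rate in \eqref{e.holder} that corresponds to the exponent $\theta$. Let $\cB$ be the space of functions $\Sigma^+\to\R^d$ with $\|\phi\|_\vartheta<\infty$. Define $(L_a\phi)(q)\coloneqq A(aq)\phi(aq)$ if $aq\in\Sigma^+$, and $(L_a\phi)(q)\coloneqq0$ otherwise.

For a nonempty allowed word $w$ of length $n$, the condition $wq\in\Sigma^+$ depends only on $q_0$. Choose a point $x_w\in\Sigma^+$ that begins with $w$. The estimate \eqref{e.telescope} holds for pairs of points of $\Sigma$, with the same proof. It shows that the function $q\mapsto A^n(wq)$, extended by zero, has $\vartheta$-norm at most $e^{o(n)}$. So $\|L_w\|\le e^{o(n)}$, and $L_w$ is within $\vartheta^ne^{o(n)}$ of the finite rank operator $\phi\mapsto A^n(w\,\cdot)\phi(x_w)$. Moreover $\|A^n(wq)\|\le\|L_w\|$. Thus $(L_a)$ is a normalized family.

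Suppose that $A$ is not product bounded. Then neither is $(L_a)$, and Lemma~\ref{l.split} gives an invariant subspace $W\ne0$ such that $\cB/W$ is critical. Let
$$
\F_q\coloneqq\{\phi(q) : \phi\in W\}\subseteq\R^d.
$$
Then $A(aq)\F_{aq}\subseteq\F_q$, and $\dim\F_q$ is lower semicontinuous. So the set where this dimension is minimal is closed and contains the preimages of its points. By irreducibility of the transition matrix, that set is $\Sigma^+$. Hence $\F$ is a nonzero invariant subbundle. It is $\theta$-H\"older, because it is locally spanned by elements of $W$.

We claim that $\F$ is proper. Otherwise, there are $\phi_1,\dots,\phi_r\in W$ such that every $\psi\in\cB$ can be written as $\sum h_i\phi_i$, with scalar functions satisfying $\|h_i\|_\vartheta\le C\|\psi\|_\vartheta$. To see this, partition $\Sigma^+$ into cylinders on which $W$ contains a frame. Modulo $W$, we then have
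$$
L_w\psi\equiv\sum_i\big(h_i(w\,\cdot)-h_i(x_w)\big)L_w\phi_i.
$$
The right side has norm at most $\vartheta^ne^{o(n)}\|\psi\|_\vartheta$. This is impossible, since $\cB/W$ is critical.

We have shown that $A$ is relatively product bounded unless it has a nontrivial $\theta$-H\"older invariant subbundle over $\Sigma^+$. The first assertion now follows from Theorem~\ref{t.extremal}.

H\"older bundles over $\Sigma^+$ are trivial. So, by induction on $d$, a H\"older change of frame makes $A$ block triangular, with at most $d$ relatively product bounded diagonal blocks. These have maximal exponents at most $0$. Expanding the products as in \eqref{e.duhamel} gives the second assertion.
\end{proof}

\section{Applications of the Ma\~n\'e lemma}\label{s.app}

Throughout this section, $T$ is a hyperbolic homeomorphism.

\subsection{Subordination}

\begin{theorem}\label{t.subordination}
Let $A$ be a quasi-compact H\"older cocycle, and let $\cA$ and $g$ be as in Theorem~\ref{t.main}. Every invariant probability measure $\mu$ satisfies
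$$
\chi_1(A,\mu)\le\beta(A)-\int g\,d\mu,
$$
and $\mu$ is Lyapunov maximizing if and only if $\operatorname{supp}\mu\subseteq\cA$. In particular, the subordination principle holds.
\end{theorem}

\begin{proof}
Integrate the logarithm of \eqref{e.upper}, divide by $n$, and let $n\to\infty$. This gives the inequality, which shows that maximizing measures are supported on $\cA$. The converse follows in the same way from \eqref{e.lower}.
\end{proof}

Consequently, the \emph{Mather set}, defined as the closure of the union of the supports of all maximizing measures, is contained in $\cA$.

From now on, $\Phi$ is a H\"older automorphism of a vector bundle $\E$ of rank $d$, with a H\"older Riemannian norm. Let $\chi_1\ge\dots\ge\chi_d$ be its Lyapunov exponents. Theorem~\ref{t.subordination} also covers the maximization of $\sum c_p\chi_p(\Phi,\mu)$, whenever the differences $c_p-c_{p+1}$ are nonnegative rational numbers. Indeed, if $N$ is a common denominator, then $N\sum c_p\chi_p$ is the top exponent of
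$$
|\det\Phi|^{Nc_d}\bigotimes_{p<d}(\Lambda^p\Phi)^{\otimes N(c_p-c_{p+1})}.
$$

\subsection{A dominated splitting}

Let $\sigma_1\ge\dots\ge\sigma_d$ denote singular values. We use the criterion of Bochi and Gourmelon \cite{BGo}: over a compact invariant set, there is a dominated splitting with a dominating bundle of rank $p<d$ if and only if the ratio $\sigma_{p+1}(\Phi^n_x)/\sigma_p(\Phi^n_x)$ decays exponentially, uniformly in $x$.

We also use standard properties of dominated splittings; see \cite{CP}. They extend to the maximal invariant set of a small neighborhood, and their bundles are H\"older when $\Phi$ is. They persist under $C^0$ perturbations. The dominating bundle is the fixed point of a uniformly contracting graph transform, so it is locally a Lipschitz function of the automorphism, in the $C^0$ norms.

\begin{proposition}\label{p.dominated}
Let $p$ be the largest integer such that $\beta(\Lambda^p\Phi)=p\beta(\Phi)$, and let $Y$ be the Mather set of $\Lambda^p\Phi$. Then $\E|_Y$ has a dominated splitting whose dominating bundle $\F$ has rank $p$; if $p=d$, this means that $\F=\E|_Y$. For every invariant probability measure $\mu$ on $Y$,
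$$
\int\log|\det(\Phi|_\F)|\,d\mu=p\beta(\Phi).
$$
\end{proposition}

\begin{proof}
Assume that $\beta(\Phi)=0$. By Theorem~\ref{t.main}, applied to $\Lambda^p\Phi$, we have $\|\Lambda^p\Phi^n_x\|\ge e^{-o(n)}$ uniformly for $x\in Y$. If $p<d$, then $\beta(\Lambda^{p+1}\Phi)<0$. So there is $\delta>0$ such that, for $x\in Y$,
$$
\sigma_p(\Phi^n_x)\ge\frac{\|\Lambda^p\Phi^n_x\|}{\|\Phi^n_x\|^{p-1}}\ge e^{-o(n)},
\qquad
\sigma_{p+1}(\Phi^n_x)=\frac{\|\Lambda^{p+1}\Phi^n_x\|}{\|\Lambda^p\Phi^n_x\|}\le Ce^{-\delta n}.
$$
This gives the splitting. The integral in the statement equals $\chi_1(\Lambda^p\Phi,\mu)$, which is $0$ by Theorem~\ref{t.subordination}.
\end{proof}

\subsection{Approximation by periodic orbits}

Let $\beta_n(\Phi)$ be the largest top exponent of a periodic orbit of period at most $n$.

\begin{theorem}\label{t.periodic}
For every H\"older automorphism $\Phi$ and every $r>0$,
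$$
\beta(\Phi)-\beta_n(\Phi)=O(n^{-r}).
$$
\end{theorem}

We follow the scheme of \cite{Mor1,BG}, which relies on the closing lemma of Bressaud and Quas \cite{BQ}. In the form of \cite[Theorem~7.3]{BG}, it says the following. If $Y$ is a nonempty compact invariant subset of a subshift of finite type and $r>0$, then for all large $n$ the $n^{-r}$-neighborhood of $Y$ contains a periodic orbit of period at most $n$.

\begin{proof}
Pulling $\Phi$ back by the map $\pi$ of Lemma~\ref{l.cover}, we may assume that $X$ is a subshift of finite type. Assume also that $\beta(\Phi)=0$. Take $p$, $Y$ and $\F$ from Proposition~\ref{p.dominated}.

Let $Z$ be the set of sequences all of whose blocks of length $m$ occur in $Y$. It is a subshift of finite type, and it contains every orbit that stays close enough to $Y$. If $m$ is large, the dominated splitting extends to $Z$. Then $f\coloneqq\log|\det(\Phi|_\F)|$ is H\"older on $Z$, and for each invariant probability measure $\nu$ on $Z$,
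\begin{equation}\label{e.det}
\int f\,d\nu\le p\,\chi_1(\Phi,\nu)\le0.
\end{equation}

The Birkhoff sums of $f$ on $Z$ are bounded above. Indeed, recode $Z$ so that it is defined by allowed pairs. Cut any allowed word after the last occurrence of its first symbol, and repeat with the rest of the word. The number of pieces is at most the number of symbols. Each piece begins and ends with the same symbol. So its sum differs by a bounded amount from the sum over a periodic orbit, or from an empty sum, and these are nonpositive by \eqref{e.det}.

Theorem~\ref{t.extremal}, applied to the scalar cocycle $e^f$, now gives a H\"older function $u$ on $Z$ such that $h\coloneqq f+u\circ T-u\le0$. Every invariant measure on $Y$ gives $h$ zero integral, and the supports of these measures are dense in $Y$. So $h$ vanishes on $Y$, and $h\ge-C\dd(\cdot,Y)^\alpha$ for some $\alpha>0$.

Let $\nu$ be the measure on the periodic orbit provided by the closing lemma. By \eqref{e.det},
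$$
\beta_n(\Phi)\ge\chi_1(\Phi,\nu)\ge\frac1p\int h\,d\nu\ge-Cn^{-r\alpha}.
$$
Since $r$ is arbitrary and $\alpha$ does not depend on it, the theorem follows.
\end{proof}

\subsection{Regularity of the maximal Lyapunov exponent}

\begin{theorem}\label{t.continuity}
Let $\Phi$ be a H\"older automorphism, and let $k$ be as in Theorem~\ref{t.main}. If $\Psi$ is a continuous automorphism covering $T$, and $\delta\coloneqq\sup_x\|\Psi_x-\Phi_x\|$ is small enough, then
$$
\beta(\Phi)-C\delta\le\beta(\Psi)\le\beta(\Phi)+C\delta^{1/(k+1)}.
$$
\end{theorem}

\begin{proof}
Assume that $\beta(\Phi)=0$. For $\epsilon\in(0,1]$, let $\tribar{v}_x\coloneqq\sup_{n\ge0}e^{-\epsilon n}\|\Phi^n_xv\|$. By \eqref{e.upper}, $\|v\|\le\tribar{v}_x\le C\epsilon^{-k}\|v\|$. Therefore
$$
\tribar{\Psi_xv}_{Tx}\le(e^\epsilon+C\epsilon^{-k}\delta)\tribar{v}_x,
$$
and $\beta(\Psi)\le\epsilon+C\epsilon^{-k}\delta$. The choice $\epsilon=\delta^{1/(k+1)}$ gives the upper bound.

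For the lower bound, take $p$, $Y$ and $\F$ from Proposition~\ref{p.dominated}, and an invariant probability measure $\mu$ on $Y$. Over $Y$, the automorphism $\Psi$ has an invariant bundle $\F'$ at distance at most $C\delta$ from $\F$. Hence
$$
p\beta(\Psi)\ge\int\log|\det(\Psi|_{\F'})|\,d\mu\ge\int\log|\det(\Phi|_\F)|\,d\mu-C\delta=-C\delta.\qedhere
$$
\end{proof}

\appendix

\section{Appendix: Proofs of the shadowing lemmas}\label{s.technical}

\begin{proof}[Property {\upshape(H1)} for the homeomorphisms of \cite{BG}]
Let $z_j$ be the intersection of the local unstable set of $T^jx$ with the local stable set of $T^jy$, for $|j|\le m$. By the axioms in \cite[\S2.4]{BG}, this point is within $C\delta$ of both $T^jx$ and $T^jy$. If $\delta$ is small, uniqueness of the intersection gives $z_{j+1}=Tz_j$. Iterating backwards from time $m$, we find $\dd(z_0,x)\le C\lambda^m\delta$. Iterating forwards from time $-m$, we find $\dd(z_0,y)\le C\lambda^m\delta$.
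\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.cover}]
Let $\delta\coloneqq\delta_0/(2C_0)$. Let $\cS\subseteq X$ be a finite $\eta$-dense set, where $(1+\operatorname{Lip}T)\eta\le\delta$. Allow a pair $ab$ when $\dd(Ta,b)\le\delta$. By (H2) and (H1), each $\omega\in\Sigma$ is $C_0\delta$-shadowed by the orbit of a unique point $\pi(\omega)$. Uniqueness gives $\pi\circ\sigma=T\circ\pi$, and (H1) shows that $\pi$ is H\"older. Finally, if $\dd(\omega_j,T^jx)\le\eta$ for all $j$, then $\omega\in\Sigma$ and $\pi(\omega)=x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.shadow}]
Let $\delta_1\coloneqq\delta_0/(2C_0)$. Extend the string in both directions by true orbits, and put $\eta_i\coloneqq\dd(Tx_i,x_{i+1})$. Let $y$ be the shadowing point given by (H2), which is unique by (H1).

Fix $j$. For $m\ge0$, consider the sequence that equals $(x_i)$ for $|i-j|\le m$ and is continued by true orbits. Let $y_m$ be the position at time $j$ of its shadowing orbit. Then $y_0=x_j$, and $y_m=T^jy$ for large $m$. By (H2) and (H1),
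$$
\dd(y_m,y_{m+1})\le2C_0^2\lambda^m\max_{|i-j|\le m+1}\eta_i.
$$
Since $t\mapsto t^\theta$ is subadditive, summing over $m$ gives $\dd(x_j,T^jy)^\theta\le C\sum_i\lambda^{\theta|i-j|}\eta_i^\theta$. Now sum over $j$.
\end{proof}

\section{Appendix: An example and some questions}\label{s.example}

\subsection{Polynomial growth of arbitrary degree in dimension four}

\begin{theorem}\label{t.example}
For every $k\ge2$ there is a Lipschitz cocycle $A\colon\{1,\dots,k\}^\Z\to\GL(4,\R)$ over the full shift such that
$$
C^{-1}n^k\le\sup_x\|A^n(x)\|\le Cn^k\qquad\text{for all }n\ge1.
$$
Consequently, there are irreducible Lipschitz automorphisms over full shifts that have no extremal norm.
\end{theorem}

\begin{proof}
Let $\lambda\coloneqq1/4$, and use the metric $\dd(x,y)\coloneqq\lambda^{\min\{|i|\,:\,x_i\ne y_i\}}$. We say that $x$ has a \emph{cut} between $i$ and $i+1$ if $x_{i+1}<x_i$. The cuts divide $x$ into non-decreasing blocks, which we call \emph{runs}. Runs may be infinite.

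We will take $A\coloneqq B\otimes D$, where $B$ and $D$ are $2\times2$ cocycles. The first factor grows like $n^k$ along a run. The second prevents the gains of different runs from being multiplied.

Let $B(x)\coloneqq\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ if $x_0$ is odd, and let $B(x)$ be the transpose if $x_0$ is even. Let
$$
\Delta\coloneqq\begin{pmatrix}1&0\\0&\lambda^2\end{pmatrix},\qquad
P_\ell\coloneqq\begin{pmatrix}\lambda^\ell&1\\1&0\end{pmatrix},\qquad
Q_\ell\coloneqq\begin{pmatrix}1&0\\\lambda^\ell&1\end{pmatrix},
$$
with the convention $\lambda^\infty=0$. If there is no cut between $0$ and $1$, put $D(x)\coloneqq\Delta$. Otherwise put $D(x)\coloneqq P_{\ell'}Q_\ell^{-1}\Delta$, where $\ell$ is the length of the run that ends at $0$, and $\ell'$ is the length of the run that starts at $1$. The cocycle $D$ is invertible and Lipschitz.

\smallskip\noindent\emph{Upper bound.}
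Suppose that the cuts divide $x_0\cdots x_{n-1}$ into $s$ pieces, of lengths $m_1,\dots,m_s$. We claim that
\begin{equation}\label{e.cutting}
\|D^n(x)\|\le C\sum_{i=1}^s\lambda^{n-m_i}.
\end{equation}
This is clear if $s=1$. Otherwise, let $\ell_1\ge m_1$ and $\ell_s\ge m_s$ be the lengths of the runs that contain the first and the last piece. Up to a bounded factor on the left, $D^n(x)$ equals $H_s\cdots H_1$, where
\begin{gather*}
H_1\coloneqq Q_{\ell_1}^{-1}\Delta^{m_1}=\begin{pmatrix}1&0\\-\lambda^{\ell_1}&\lambda^{2m_1}\end{pmatrix},\qquad
H_s\coloneqq\Delta^{m_s}P_{\ell_s}=\begin{pmatrix}\lambda^{\ell_s}&1\\\lambda^{2m_s}&0\end{pmatrix},\\
H_i\coloneqq Q_{m_i}^{-1}\Delta^{m_i}P_{m_i}=\begin{pmatrix}\lambda^{m_i}&1\\0&-\lambda^{m_i}\end{pmatrix}\qquad\text{for }1<i<s.
\end{gather*}
Expand an entry of this product as a sum over sequences of indices. The middle factors are upper triangular. So each nonzero term uses exactly one of the following: the first row of $H_1$, the off-diagonal entry of a middle factor, or the second column of $H_s$. Every other factor $H_i$ contributes at most $\lambda^{m_i}$ in absolute value. This proves \eqref{e.cutting}.

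Along a single piece, the product of $B$ consists of at most $k$ powers of unipotent matrices, so its norm is at most $(1+n)^k$. Also $\|B\|\le2$. Thus $\|B^n(x)\|\le2^{n-m_i}(1+n)^k$ for each $i$. Since $n-m_i\ge s-1$,
$$
\|A^n(x)\|=\|B^n(x)\|\,\|D^n(x)\|\le C(1+n)^k\sum_{i=1}^s2^{-(n-m_i)}\le C(1+n)^k\,s\,2^{1-s}\le Cn^k.
$$

\smallskip\noindent\emph{Lower bound.}
It is enough to consider $n\ge k$. Let $m\coloneqq\lfloor n/k\rfloor$, and take a non-decreasing sequence $x$ in which $x_0\cdots x_{n-1}$ contains each symbol at least $m$ times. Then $D^n(x)=\Delta^n$ has norm $1$, and some entry of $B^n(x)$ is at least $m^k$.

\smallskip
For the last assertion, take $k\ge4$, and note that $\beta(A)=0$. Choose a maximal flag of invariant Lipschitz subbundles. The quotient automorphisms are irreducible, and their maximal exponents are at most $0$. There are at most four of them. If they all had extremal norms, expanding the block triangular products would give $\|A^n(x)\|\le Cn^3$, which is false.
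\end{proof}

\subsection{Questions}

The example shows that some bunching is necessary in the main theorem of \cite{BG}. We do not know whether ordinary fiber-bunching is enough there in all dimensions. By Theorem~\ref{t.extremal}, this is now only a matter of boundedness of products. Our method leaves two other points open.

\begin{question}
Does the subordination principle hold for $\sum c_p\chi_p(\Phi,\mu)$, for every H\"older automorphism $\Phi$ and all real numbers $c_1\ge\dots\ge c_d$?
\end{question}

\begin{question}
Can the constants in the bound $\|A^n(x)\|\le Cn^ke^{n\beta(A)}$ be chosen locally uniformly in $A$, in the H\"older topology? This would make the maximal exponent locally, and not just pointwise, H\"older continuous.
\end{question}

\end{document}
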